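\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbS}{\mathbb S}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Milnor's rank of spheres of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Milnor's rank of a closed manifold is the largest number of commuting, everywhere independent vector fields on it. We prove that, for every $k$, a sphere of sufficiently large dimension carries $k$ commuting independent $C^\infty$ vector fields as soon as it carries $k$ independent ones. Hence the rank of $\bbS^n$ is the Radon--Hurwitz--Adams number for all $n$ outside a set of density zero. The main step is a stabilization theorem, which turns any foliation with trivial tangent bundle on a closed manifold into a locally free $\bbR^k$-action on the product of the manifold with a ball. Its proof uses a nonsingular version of a totally hyperbolic action, which can be cut along curved hypersurfaces.
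\end{abstract}

\maketitle

{\small \tableofcontents}

\section{Introduction}

Which closed manifolds carry many commuting vector fields? Zung and Minh \cite{ZM} studied this question for $n$ vector fields on an $n$-manifold, allowing nondegenerate singularities. They compared their toric rank with an older invariant, for which no singularities are allowed. The {\bf rank} of a closed manifold $M$, in the sense of Milnor, is the largest $k$ such that $M$ admits a locally free $\bbR^k$-action, i.e. $k$ commuting vector fields which are independent at every point. The problem of computing it, starting with spheres, was raised by Milnor in 1963; see \cite{Lima,Thomas}.

The rank is at most the {\bf span}, the largest number of everywhere independent vector fields. By the theorem of Hurwitz, Radon and Adams \cite{Adams},
\begin{equation}\label{eq:adams}
\spn \bbS^n = 8a+2^b-1 \quad\text{if}\quad n+1=2^{4a+b}\cdot(\text{odd}),\quad 0\le b\le 3 .
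\end{equation}
The classical results on the rank show that it can be smaller than the span. Lima \cite{Lima} proved that $\bbS^3$ has rank $1$, and Rosenberg \cite{Rosenberg} proved the same for $\bbS^2\times\bbS^1$. Closed orientable $n$-manifolds of rank $n-1$ were classified in \cite{RRW,CR}. These results rest on the theory of foliations of codimension one. We have not found in the literature a sphere of rank greater than $1$.

We show that, for a fixed number of vector fields on a sphere of large dimension, commutativity imposes no additional condition. Throughout the paper, all manifolds, maps and vector fields are of class $C^\infty$.

\begin{thm}[Rank of spheres]\label{thm:main}
For every $k\ge1$ there is a number $n_0(k)$ such that, for $n\ge n_0(k)$, the sphere $\bbS^n$ admits a smooth locally free $\bbR^k$-action if and only if it admits $k$ everywhere independent vector fields.
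\end{thm}

\begin{cor}\label{cor:density}
For each $s\ge0$, the equality $\rank \bbS^n=\spn \bbS^n$ holds for all but finitely many $n$ with $n+1=2^s\cdot(\text{odd})$. In particular, it holds for all $n$ outside a set of density zero.
\end{cor}

For example, for all large $j$ the spheres $\bbS^{16j+7}$, $\bbS^{32j+15}$ and $\bbS^{256j+127}$ have rank exactly $7$, $8$ and $15$. Our bound $n_0(k)$ is very large, so the theorem does not settle Milnor's problem for every sphere. In particular, it says nothing about $\bbS^7$.

Theorem \ref{thm:main} comes from a general fact (Theorem \ref{thm:stable}). For every $k$ there is an $N$ with the following property: if the boundary of a compact manifold $P$ has a $k$-dimensional foliation with trivial tangent bundle, then $\partial(P\times D^N)$ has rank at least $k$.

The difficulty is that commuting vector fields can be patched together with cut-off functions only when these functions are first integrals, and the translation action of $\bbR^k$ on itself has no nonconstant ones. We replace the translation action by a model inspired by the totally hyperbolic actions of \cite{ZM} and by their reflection principle. A generic flow of a totally hyperbolic action is gradient-like, a fact used by Bouloc \cite{Bouloc}. The same is true of our model in a suitable sense, and its Lyapunov functions can be turned into the first integrals that we need. The other ideas that we borrow are Wilson's plugs \cite{Wilson}, the nested solid tori of Cheeger and Gromov \cite{CG}, and Po\'enaru's pleating \cite{Poenaru}. We also use Thurston's existence theorem for foliations \cite{Thurston} and the wrinkling theorem of Eliashberg and Mishachev \cite{EM}.

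The sections are arranged as follows.

In Section \ref{sec:systems} we fix the terminology.

In Section \ref{sec:large} we construct spheres of arbitrarily large rank, with no attempt at efficiency (Theorem \ref{thm:unbounded}). They serve as auxiliary factors afterwards.

In Section \ref{sec:model} we use one such sphere to build a {\bf sawtooth function} (Lemma \ref{lem:saw}) and the {\bf model system} (Definition \ref{defn:model}).

In Section \ref{sec:cut} we prove the {\bf cutting theorem} (Theorem \ref{thm:cut}), which is the key point of the paper.

In Section \ref{sec:stable} we prove the {\bf stabilization theorem} (Theorem \ref{thm:stable}).

In Section \ref{sec:spheres} we construct the required foliations of spheres and deduce Theorem \ref{thm:main}.

\section{Commuting systems}\label{sec:systems}

\begin{defn}
A {\bf $k$-system} on a manifold is a linear map $t\mapsto X_t$ from $\bbR^k$ to the space of vector fields, such that $[X_t,X_{t'}]=0$ for all $t,t'$. It is {\bf regular} at $p$ if $X_t(p)\ne0$ for all $t\neq0$, and regular if it is regular everywhere. A {\bf first integral} is a function annihilated by all the $X_t$.
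\end{defn}

On a closed manifold, a regular $k$-system is the same as a locally free $\bbR^k$-action. The following two rules will be used without comment.

a) Given a family of commuting vector fields, all their linear combinations whose coefficients are common first integrals of the family commute with each other.

b) A smooth family of systems on $M$, parametrized by a manifold $B$, is a system on $M\times B$.

We often write a $(k+1)$-system as $(X_t,X_*)$, where $t\in\bbR^k$ and $X_*$ is the last vector field. A system on $\bbS^{m-1}$ is also regarded, by rule b), as a system on $\bbR^m\setminus\{0\}$ tangent to the concentric spheres.

\section{Spheres of large rank}\label{sec:large}

\subsection{Products of spheres}

\begin{lemma}\label{lem:hopf}
If $j\ge4k$, then $\bbS^1\times\bbS^j$ has a regular $k$-system.
\end{lemma}

\begin{proof}
Write the points of $\bbR^{j+1}$ as $(z,z',\tau)\in\bbC^k\times\bbC^k\times\bbR^{j+1-4k}$. Let $d(z)$ be the distance from $z$ to the torus $\{|z_1-1|=\dots=|z_k-1|=1\}$, which passes through $0$. Let $U$ be the $k$-system which rotates each $z_a$ about $1$. It is regular on the compact neighborhood of the origin
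$$Q=\{d(z)^2+|z'|^2+|\tau|^2\le1/4\}.$$
For small $\delta>0$ put $g(z,z',\tau)=\delta(z',z,\tau)$. Then $g(Q)\subset\operatorname{int}Q$. The system $U'=g_*U$ rotates the coordinates of $z'$ about $\delta$, and commutes with $U$. The function
$$G=d(z)^2+\delta^2d(z'/\delta)^2+|\tau|^2$$
is invariant under $U$ and $U'$. On $\{G<\delta^2\}$ it is smooth and $U'$ is regular. We have $G\le\delta^2/4$ on $g(Q)$, because $d(z)\le|z|$, and $G>\delta^2$ on $\partial Q$ if $\delta$ is small.

Take a function $\zeta$ of $G$ equal to $1$ for $G\le\delta^2/3$ and to $0$ for $G\ge\delta^2/2$. Since $U$ and $U'$ move different variables, $(1-\zeta)U+\zeta U'$ is a regular system on $Q\setminus\operatorname{int}g(Q)$. It equals $U$ near $\partial Q$ and $g_*U$ near $g(\partial Q)$. It therefore defines a regular system on $(\bbR^{j+1}\setminus\{0\})/\langle g\rangle$. This quotient is the mapping torus of an element of $SO(j+1)$, so it is diffeomorphic to $\bbS^1\times\bbS^j$.
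\end{proof}

\begin{lemma}\label{lem:product}
If $m$ is even and $j\ge4k$, then $\bbS^{m-1}\times(\bbS^j)^{m/2}$ has a regular $k$-system.
\end{lemma}

\begin{proof}
Regard $\bbS^{m-1}$ as the unit sphere of $\bbC^{m/2}$. Where $z_a\ne0$, let $X^{(a)}$ be the system of Lemma \ref{lem:hopf} acting on $\arg z_a$ and on the $a$-th factor $\bbS^j$. These systems involve disjoint sets of variables and preserve all the $|z_a|$. Take $\sum_af(|z_a|)X^{(a)}$, where $f$ vanishes near $0$ and is positive on $[1/m,1]$.
\end{proof}

\subsection{Adding one vector field}

\begin{prop}\label{prop:step}
Let $m\ge16$ be even and put $c=2^{m/2}$. If $S=\bbS^{m-1}$ has a regular $r$-system $Y$, with $r\geq 1$, then $\bbS^{cm-1}$ has a regular $(r+1)$-system.
\end{prop}

\begin{proof}
Fix a nonzero vector $e\in\bbR^r$.

\underline{Step 1}: \emph{A system with $c$ singular cores.}

Let $M$ be the unit sphere of $(\bbR^m)^c$, with coordinates $w_1,\dots,w_c\in\bbR^m$, and let $Y^{(i)}$ be $Y$ acting on $w_i$. Put $\epsilon=1/(4c)$ and $f_i=f(|w_i|)$, where $f\ge0$ is positive exactly on $(\epsilon,\infty)$. Consider the $(r+1)$-system
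\begin{equation}\label{eq:join}
X_t=\sum_if_iY^{(i)}_t,\qquad X_*=\sum_i i\,f_iY^{(i)}_e .
\end{equation}
If $f_i,f_j>0$ for some $i\ne j$, then $X_t+sX_*=0$ implies $t+ise=t+jse=0$, hence $t=0$ and $s=0$. So the system is regular outside the disjoint cores
$$C_i=\{|w_j|\le\epsilon\ \text{for all}\ j\ne i\},\qquad i=1,\dots,c.$$

\underline{Step 2}: \emph{Joining the cores.}

For $1\le i<c$, let $j\equiv i+2$ and $l\equiv i+3$ modulo $c$. Where $w_j,w_l\ne0$, put $\tau=\arctan(|w_l|/|w_j|)$. Choose a function $\vartheta(\tau)$ equal to $0$ near $\pi/6$ and to $\pi/2$ near $\pi/3$, and replace the coordinates $w_i,w_{i+1}$ by
$$x=\cos\vartheta\, w_i+\sin\vartheta\, w_{i+1},\qquad x'=-\sin\vartheta\, w_i+\cos\vartheta\, w_{i+1}.$$
Let $\Gamma_i\subset M$ be the closure of the set where $x,w_j,w_l$ are the only nonzero coordinates and $(|x|,\tau)$ lies on the U-shaped path
$$\big([\epsilon/2,1)\times\{\pi/6,\pi/3\}\big)\ \cup\ \big(\{\epsilon/2\}\times[\pi/6,\pi/3]\big).$$
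On its two legs we have $x=w_i$ and $x=w_{i+1}$ respectively. Thus $\Gamma_i$ joins $C_i$ to $C_{i+1}$, and it meets no other core. Apart from their ends $\{|x|=1\}$, the $\Gamma_i$ are disjoint, as one sees by looking at which of $w_1,\dots,w_c$ are nonzero.

Let $g_i\ge0$ be a function of $|x|$, $|x'|$ and the norms of the remaining coordinates, which is positive on $\Gamma_i\cap\{|x|\le2\epsilon\}$ and is supported in a small neighborhood of this set. For each $i$, add to $X_t$ the vector field $g_iY_t$, with $Y_t$ acting on $x$.

Near each point of $\supp g_i$, either $\vartheta$ is constant, equal to $0$ or $\pi/2$, or else $f_i=f_{i+1}=0$. In both cases the new term commutes with all the terms of \eqref{eq:join}. The $w_j$- and $w_l$-components are unchanged, and $f_j,f_l>0$ on $\supp g_i$. So we still have a system which is regular outside the cores. We keep calling it $X$.

\underline{Step 3}: \emph{A product form near $\Gamma=\bigcup C_i\cup\bigcup\Gamma_i$.}

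Near $C_i$ put $x=w_i$. The spheres obtained by varying $x/|x|$, with $|x|$ and the other coordinates fixed, are then well defined near $\Gamma$. They identify a neighborhood of $\Gamma$ with a product $S\times B$, where $\dim B=(c-1)m$. On this neighborhood
$$X_t=aY_t+Z_t,\qquad X_*=bY_e+Z_*,$$
where $Z$ is an $(r+1)$-system on $B$, and $a>0$ and $b$ are first integrals of $Z$. The system is regular exactly where the vector field
$$\eta=X_*-(b/a)X_e=Z_*-(b/a)Z_e$$
on $B$ is nonzero. Near $C_i$ we have $\eta=\sum_{j\ne i}(j-i)f_jY_e^{(j)}$. This is a product of vector fields on copies of $\bbR^m$, each of which vanishes on a ball and is tangent to the spheres around that ball. Hence each core contributes $1$ to the total index of $\eta$.

Sums of bump functions of $|x|$, $|x'|$ and the other norms give a first integral which has compact support in $B$ and is positive on $\Gamma$. Composing it with a step function, we get a compactly supported first integral $\zeta:B\to[0,1]$ equal to $1$ near $\Gamma$. Replace $X$ by
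$$X'_t=(1-\zeta)X_t+\zeta Y_t,\qquad X'_*=\eta+(1-\zeta)(b/a)X'_e .$$
This system equals $X$ where $\zeta=0$, and has the same singular set. Since $\Gamma$ is connected, there is a connected open set $B_0\subset B$, containing all the zeros of $\eta$, such that $X'=(Y_t,\eta)$ on $S\times B_0$. The total index of $\eta$ is $c$, and we may change $\eta$ arbitrarily on a compact subset of $B_0$.

\underline{Step 4}: \emph{Removing the zeros.}

Let $P=(\bbS^{2c-4})^{m/2}$. Then $\chi(P)=c$, the manifold $P\times\bbR^m$ has the same dimension as $B_0$, and it embeds in a ball of $B_0$. Let $Y'$ be $Y$ acting on the factor $\bbR^m$, and let $\varrho$ be the radius in this factor. The vector field $Y'_e$ is tangent to the boundary of $P\times\{\varrho\le1\}$, so it encloses the index $\chi(P)=c$. By Hopf's theorem on vector fields, we may assume that $\eta=Y'_e$ near $\varrho=1$ and that $\eta$ has no zeros outside $P\times\{\varrho<1\}$.

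Since $2c-4\ge4m\ge4(r+1)$, Lemma \ref{lem:product} gives a regular system $(H_t,H_*)$ on $S\times P$. We redefine our system on $S\times P\times\{\varrho\le1\}$ in three stages, as $\varrho$ decreases from $1$ to $1/2$.

i) Pass from $(Y_t,Y'_e)$ to $(Y'_t,-Y_e)$ through the regular systems
$$(\cos\omega\,Y_t+\sin\omega\,Y'_t,\ -\sin\omega\,Y_e+\cos\omega\,Y'_e),\qquad \omega=\omega(\varrho).$$

ii) Keep $Y'_t$, and take as last vector field a nowhere zero vector field on $S\times P\times\bbR_\varrho$ which passes from $-Y_e$ to $\partial_\varrho$ and then to $H_*$.

iii) Keep $H_*$, and interpolate linearly from $Y'_t$ to $H_t$.

For $\varrho\le1/2$ we use $(H_t,H_*)$. The result is a regular system on $M$.
\end{proof}

Starting from the Hopf vector field on $\bbS^{15}$, we obtain by induction:

\begin{thm}\label{thm:unbounded}
For every $r$ there is a sphere with a regular $r$-system.
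\end{thm}

\section{The model system}\label{sec:model}

From now on we fix $k$, and a sphere $\bbS^{m-1}$ with a regular $(k+1)$-system $(Y_t,Y_*)$.

\subsection{A sequence of patterns on $\bbR^m$}

Choose $R>5$ and diffeomorphisms $H_0,H_1$ of $\bbR^m$, equal to the identity on $\{|w|\ge R\}$, which send $\{|w|\le5\}$ to two disjoint balls. Put $\rho_i(w)=|H_i^{-1}(w)|$, and let $(Y^i_t,Y^i_*)$ be the image of $(Y_t,Y_*)$ under $H_i$. This system is regular where $\rho_i>0$ and preserves $\rho_i$.

Fix functions $\gamma,\delta:\bbR\to[0,1]$ such that $\gamma=0$ on $(-\infty,1]$, $\gamma=1$ on $[2,\infty)$, $\delta=\gamma$ on $(-\infty,3]$, and $\delta=0$ on $[4,\infty)$. Put
$$o=\gamma(|w|-R),\qquad D=\{|w|\le R+2\},\qquad A_i=\{2<\rho_i<3\}.$$
We define functions $\beta_n:\bbR^m\to[0,1]$, $k$-systems $Z^n$, compact sets $K_n$, open sets $U_n$ and indices $i(n)$ as follows:
$$
\begin{array}{c|l|l}
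n&\beta_n&Z^n_t\\ \hline
0&\gamma(\rho_0)&\gamma(\rho_0)Y^0_t\\
1&\delta(\rho_0)+o&\delta(\rho_0)Y^0_t+oY_t\\
2&\delta(\rho_0)+\delta(\rho_1)+o&\delta(\rho_0)Y^0_t+\delta(\rho_1)Y^1_t+oY_t\\
3&\delta(\rho_1)+o&\delta(\rho_1)Y^1_t+oY_t
\end{array}
$$
$$
\begin{array}{c|l|l|c}
n&K_n&U_n&i(n)\\ \hline
0&\{\rho_0\le2\}&\{\rho_0>2\}&0\\
1&D\setminus A_0&\{0<\rho_1<5\}&1\\
2&D\setminus(A_0\cup A_1)&\{0<\rho_0<5\}&0\\
3&D\setminus A_1&\{\rho_1>2\}&1
\end{array}
$$
We extend these data to all $n\in\bbZ$ by the rule that replacing $n$ by $n+4$ exchanges the indices $i=0$ and $i=1$. Two properties can be read off the tables.

\begin{itemize}
\item[P1)] Near each point there is an $i$ such that $\beta_n$ is a function of $\rho_i$ and $Z^n_t=\beta_nY_t^i$. Outside $K_n$ we have $\beta_n=1$.
\item[P2)] On $U_n$ one can take $i=i(n)$ in P1, both for $n$ and for $n+1$. The pairs $(\beta_n,Z^n)$ and $(\beta_{n+1},Z^{n+1})$ coincide outside a closed subset of $\bbR^m$ contained in $U_n$, namely $\{\rho_{i(n)}\ge3\}$ or $\{1\le\rho_{i(n)}\le4\}$.
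\end{itemize}

Choose a function $s_n:\bbR^m\to[0,1]$ of $\rho_{i(n)}$, supported in $U_n$ and equal to $1$ on the closed set of P2.

\subsection{The sawtooth function}

In $E=\bbR\times\bbR^m$, with coordinates $(x,w)$, we place the $n$-th pattern over the interval $J_n$, and we pass to the next pattern over $I_n$, where
$$J_n=[n-\tfrac13,n+\tfrac13],\qquad I_n=[n+\tfrac13,n+\tfrac23].$$
Consider the closed set
$$\Omega=\bigcup_n\ [n-\tfrac23,n+\tfrac23]\times K_n\ \subset E .$$

\begin{lemma}[Sawtooth function]\label{lem:saw}
There are functions $\kappa(x)$ and $\psi(x,w)$ with the following properties.

i) The functions $\kappa-x$, $\psi-x$ and $\kappa'$ are bounded. Moreover $\kappa'\ge0$, and $\kappa\in4\bbZ$ wherever $\kappa'=0$.

ii) On $\Omega$ we have $d_w\psi=0$ and $-\kappa'\le\partial_x\psi\le0$. At the points of $\Omega$ where $\kappa'=0$ we have $\psi\in4\bbZ$.

iii) For $x$ near $I_n$ we have $\partial_x\psi=\kappa'=0$. For such $x$, the restriction of $\psi$ to $U_n$ is a function of $\rho_{i(n)}$, and it is equal to a constant $\psi_n$ on $U_n\cap(K_n\cup K_{n+1})$.

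iv) For $|x-n|\le2/3$, the function $\psi(x,\cdot)$ is a first integral of $Z^n$. For $|w|\ge R$, the function $\psi$ does not depend on $w$.
\end{lemma}

Thus $x-\psi$ is bounded, although its derivative with respect to $x$ is at least $1$ on all of $\Omega$. This is our {\bf sawtooth function}.

\begin{proof}
Put $p_i=\gamma(\rho_i-1)$, which is $0$ for $\rho_i\le2$ and $1$ for $\rho_i\ge3$. Let $\sigma(x)$ be $-1$ for $x\le-1/4$ and $1$ for $x\ge1/4$. Let $\lambda(x)$ be $0$ for $x\le7/4$ and $1$ for $x\ge9/4$, with $\lambda'>0$ in between. For $-1/3\le x\le11/3$ put
$$\kappa=4\lambda,\qquad \psi=4\sigma(1-\lambda)p_0+4\lambda(1-p_1).$$
Extend these functions by the rule that replacing $x$ by $x+4$ adds $4$ to both and exchanges $p_0$ with $p_1$. The extension is smooth, because $\psi=-4p_0$ near $x=-1/3$ and $\psi=4-4p_1$ near $x=11/3$.

The function $\psi$ has the following form.

For $|x|<1/3$ it is $4\sigma p_0$, and $p_0=0$ on $K_0$.

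For $1/4\le x\le7/4$ it is $4p_0$, and $K_0,K_1,K_2$ avoid $A_0$.

For $5/3<x<7/3$ the slice of $\Omega$ is $K_2$. Here $\psi=0$ on $\{\rho_0\le2\}$, $\psi=4$ on $\{\rho_1\le2\}$, and $\psi=4-\kappa$ on the rest of $K_2$.

For $9/4\le x\le15/4$ it is $4-4p_1$, and $K_2,K_3,K_4$ avoid $A_1$.

All the assertions follow from this list and from the fact that $p_i=1$ on $\{\rho_{1-i}\le5\}$ and on $\{|w|\geq R\}$. The constants in iii) are $\psi_0=\psi_1=4$ and $\psi_2=\psi_3=0$.
\end{proof}

\subsection{The model}

For each $n$, choose a function $\phi_n:I_n\to[0,1]$ equal to $0$ near the left end and to $1$ near the right end. Choose also $b_n:I_n\to[0,1]$ vanishing near both ends and equal to $1$ on $\supp\phi_n'$. We define a function $\beta$, a $k$-system $Z$ and a vector field $\xi$ on $E$. Over $J_n$ they are $\beta_n$, $Z^n$ and $\partial_x$. Over $I_n$ they are
\begin{gather*}
\beta=(1-\phi_n)\beta_n+\phi_n\beta_{n+1},\qquad Z=(1-\phi_n)Z^n+\phi_nZ^{n+1},\\
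\xi=(1-b_ns_n)\,\partial_x+b_ns_n\,Y_*^{i(n)} .
\end{gather*}

\begin{lemma}\label{lem:block}
i) The vector field $\xi$ has no zeros and commutes with $Z$. Both preserve $\beta$, and $1-\beta$ is supported in $\Omega$.

ii) Where $\beta=0$ we have $Z=0$. Where $\beta>0$ we have $Z_t\notin\bbR\xi$ for all $t\ne0$.

iii) We have $\xi\kappa=\kappa'$, $\xi\psi=\partial_x\psi$, and $Z_t\kappa=Z_t\psi=0$.
\end{lemma}

\begin{proof}
By P1 and P2, near each point there is an $i$ such that
$$Z_t=\beta Y^i_t,\qquad \xi=(1-b)\partial_x+bY^i_*,$$
where $\beta$ and $b$ are functions of $(x,\rho_i)$, and $b=1$ wherever $\partial_x\beta\ne0$. Hence $\xi\beta=Z_t\beta=0$ and $[\xi,Z_t]=(\xi\beta)Y^i_t=0$. This gives i). Assertion ii) follows from the regularity of $(Y^i_t,Y^i_*)$. Assertion iii) follows from parts iii) and iv) of Lemma \ref{lem:saw}.
\end{proof}

Put $W=(\bbR^m)^k$, so that $E^k=\bbR^k\times W$ has coordinates $(x_j,w_j)$, $1\le j\le k$. A superscript $(j)$ will denote an object on the $j$-th factor $E$. For $t\in\bbR^k$ put
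$$\xi_t=\sum_jt_j\xi^{(j)},\qquad \alpha=\prod_j(1-\beta^{(j)}).$$

\begin{defn}\label{defn:model}
The {\bf model system} on $\bbR^k\times W$ is
\begin{equation}\label{eq:model}
X_t=\alpha\,\xi_t+\sum_jZ_t^{(j)} .
\end{equation}
\end{defn}

By Lemma \ref{lem:block} this is a $k$-system, and it is regular. Indeed, if some $\beta^{(j)}$ is positive, then the component of $X_t$ along the $j$-th factor $E$ is nonzero for $t\ne0$. Otherwise $X_t=\xi_t$.

\begin{remark}
The set $\{\beta<1\}\subset E$ is a thickened zigzag. It goes forward along the first ball, backward through the complement of the two balls, and forward again along the second ball. The flow of $\xi$ always points to the right, so along the zigzag its direction alternates, as for a totally hyperbolic $\bbR$-action on a line. The model therefore imitates a totally hyperbolic $\bbR^k$-action with cubical domains \cite{ZM}. The fields which would vanish on the walls move along the auxiliary spheres instead. This picture is not used in the proofs.
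\end{remark}

\section{The cutting theorem}\label{sec:cut}

Let $\cF$ be a foliation of dimension $k$ and codimension $q$ on a manifold $V$, and write $d_\cF$ for the differential along the leaves. A map $u$ from an open subset of $V$ to $\bbR^k$ is a {\bf leafwise immersion} if $d_\cF u$ is invertible. Given such a map and $\varepsilon>0$, we use $x=u/\varepsilon$ as local coordinates on the leaves. The fields $\xi^{(j)}$, $Z^{(j)}_t$ and the model system then lift to the product of the domain of $u$ with $W$, tangentially to $\cF\times W$. We denote the lifted model system by $X^u$, leaving $\varepsilon$ out of the notation.

The next theorem says that, with the help of one more direction $\partial_\theta$, the system $X^u$ can be made to preserve a function which separates two given regions.

\begin{thm}[Cutting]\label{thm:cut}
Let $O\subset V$ be an open set on which $\cF$ is defined by a submersion $y:O\to\bbR^q$. Let $h:V\to\bbR$ be a function, and let $I$ be a compact interval of positive length such that $C=h^{-1}(I)$ is a compact subset of $O$. Let $u$ be a leafwise immersion defined near $C$.

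Then, for every sufficiently small $\varepsilon$, there are a smooth family $X^s$, $0\le s\le1$, of regular $k$-systems on $C\times W\times\bbR$, invariant under translations of the last coordinate $\theta$, and a function $\varphi:C\times W\to[0,1]$, such that:

i) $X^0=X^u$, and $X^s=X^u$ where $h$ is close to $\partial I$;

ii) $\varphi=0$ where $h$ is close to $\min I$, and $\varphi=1$ where $h$ is close to $\max I$;

iii) $\varphi$ is a first integral of $X^1$;

iv) where $|w_j|>R+2$, we have $X^s=X^u$ and $\varphi$ does not depend on $w_j$.
\end{thm}

\begin{proof}
Put $v=(1,\dots,1)\in\bbR^k$. Let $\Omega'\subset C\times W$ be the compact set on which $(x_j,w_j)\in\Omega$ for all $j$. It contains the support of $\alpha$.

\underline{Step 1}: \emph{A Lyapunov function close to $h$.}

The map $(u,y)$ is a local diffeomorphism on a compact neighborhood of $C$, and $\kappa-x$ is bounded. So, for small $\varepsilon$, each $p\in C$ has a unique nearby point $\hat p$, depending smoothly on $p$, such that
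$$u(\hat p)=\varepsilon\big(\kappa(x_1),\dots,\kappa(x_k)\big),\qquad y(\hat p)=y(p),$$
where $x=u(p)/\varepsilon$. Define on $C\times W$ the function
\begin{equation}
L=h(\hat p)+\sqrt\varepsilon\,\sum_j\big(\kappa(x_j)-\psi(x_j,w_j)\big).
\end{equation}
Then $L-h=O(\sqrt\varepsilon)$, and $L$ is a first integral of all the $Z^{(j)}$. Locally we can write $h=H(u,y)$, where the first derivatives of $H$ are bounded by a constant $c_0$ independent of $\varepsilon$. By Lemmas \ref{lem:saw} and \ref{lem:block}, on $\Omega'$ we have
$$\xi^{(j)}L=\varepsilon\,\partial_jH\cdot\kappa'(x_j)+\sqrt\varepsilon\,(\kappa'-\partial_x\psi)(x_j,w_j)\ \ge\ (\sqrt\varepsilon-c_0\varepsilon)\,\kappa'(x_j).$$
Hence, for small $\varepsilon$, we have $\xi_vL\ge0$ on $\Omega'$.

At a point of $\Omega'$ where $\xi_vL=0$, all the $\kappa'(x_j)$ vanish. Then $u(\hat p)\in4\varepsilon\bbZ^k$, and the bounded quantities $\kappa(x_j)-\psi(x_j,w_j)$ lie in $4\bbZ$. For a fixed value of $y$, this leaves finitely many possibilities for $\hat p$, hence for $L$. Therefore the compact set
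$$\Delta=(L,y)\big(\Omega'\cap\{\xi_vL=0\}\big)\ \subset\ \bbR\times\bbR^q$$
meets each line $\bbR\times\{y\}$ in a finite set.

\underline{Step 2}: \emph{The function $\varphi$.}

Let $I'$ be the open middle third of $I$. Each point of $\bbR^q$ has a neighborhood whose product with some subinterval of $I'$ is disjoint from $\Delta$. Take a step function whose derivative is supported in this subinterval, and combine these step functions with a partition of unity on $\bbR^q$.

We obtain a function $\Phi:\bbR\times\bbR^q\to[0,1]$, equal to $0$ below $I'$ and to $1$ above $I'$, such that the support of $\partial_1\Phi$ lies in $(I'\times\bbR^q)\setminus\Delta$. Choose $B:\bbR\times\bbR^q\to[0,1]$ supported in the same open set and equal to $1$ on $\supp\partial_1\Phi$. Put $\varphi=\Phi(L,y)$.

\underline{Step 3}: \emph{Deforming the fields $\xi_t$.}

For $0\le s\le1$ put
$$b=sB(L,y),\qquad \mu=1-b+b\,\xi_vL,\qquad \nu=\partial_\theta-\xi_v .$$
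On $\Omega'$ we have $\mu>0$, because there $\xi_vL\geq 0$, and $b=0$ when $\xi_vL=0$. On the open set $\{\mu>0\}$ define
\begin{equation}
T_t=\xi_t+f_t\,\nu,\qquad f_t=\frac{b\,\xi_tL}{\mu}.
\end{equation}
A direct computation gives
\begin{equation}\label{eq:TL}
T_tL=(1-b)\,\frac{\xi_tL}{\mu},\qquad T_ty=0 .
\end{equation}

We claim that the $T_t$ commute. Since $\nu$ commutes with all the $\xi_t$, we have $[T_t,T_{t'}]=G\nu$, where $G=T_tf_{t'}-T_{t'}f_t$. Suppose first that $s<1$, and choose a function $\Psi$ of $(L,y)$ with $\partial_1\Psi=b/(1-b)$. By \eqref{eq:TL}, $f_t=T_t\Psi$. Hence
$$G=[T_t,T_{t'}]\Psi=G\,\nu\Psi=-G\,\frac{b\,\xi_vL}{1-b}.$$
This means that $G\mu=0$, so $G=0$. The case $s=1$ follows by continuity.

The $T_t$ also preserve $\alpha$. They commute with the $Z^{(j)}$, because $L$, $y$ and $\xi_tL$ are first integrals of the $Z^{(j)}$.

\underline{Step 4}: \emph{The systems $X^s$.}

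Put
$$X^s_t=\alpha\,T_t+\sum_jZ^{(j)}_t .$$
Since $\supp\alpha\subset\{\mu>0\}$, this is a smooth $k$-system on all of $C\times W\times\bbR$.

Let $t\neq0$. If some $\beta^{(j)}$ is positive, then the $(x_j,w_j)$-component of $X_t^s$ is $Z_t^{(j)}$ plus a multiple of $\xi^{(j)}$, which is nonzero by Lemma \ref{lem:block}. Otherwise $X^s_t=T_t$. If $T_t$ vanished, its $\theta$-component $f_t$ would vanish, and then $\xi_t=0$, which is impossible. So $X^s$ is regular.

Properties i) and ii) hold because $L$ is uniformly close to $h$. For $s=1$ we have $b=1$ wherever $\partial_1\Phi\ne0$, so \eqref{eq:TL} gives iii). Finally, where $|w_j|>R+2$ we have $\alpha=0$, and $L$ does not depend on $w_j$. This gives iv).
\end{proof}

\section{From foliations to actions}\label{sec:stable}

In this section $V$ is a closed manifold, and $\cF$ is a $k$-dimensional foliation on $V$ whose tangent bundle $T\cF$ is trivial.

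\subsection{Leafwise wrinkled maps}

We use the fibered wrinkling theorem of Eliashberg and Mishachev, with small wrinkles (\cite[Theorem 1.5B]{EM}; see also \cite[Section 4]{EM2}). We need only the following case.

\begin{thm}[\cite{EM}]\label{thm:EM}
Foliate $\bbT^k\times\bbT^q$ by the fibers of its projection to $\bbT^q$. Let $u$ be a map from this manifold to $\bbR^k$, and let $A$ be a field of isomorphisms from the tangent spaces of the fibers to $\bbR^k$, equal to the fiberwise differential of $u$ near a closed set $C$. Then there is a fibered wrinkled map $u'$, with arbitrarily small wrinkles, which equals $u$ near $C$ and whose regularized differential is homotopic to $A$ relative to a neighborhood of $C$.
\end{thm}

Recall what these terms mean. The map $u'$ is a fiberwise immersion outside finitely many disjoint balls. On each of these balls, in suitable fibered coordinates on the source and the target, it has the form
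$$(\mathbf y,z)\longmapsto\big(\mathbf y,\ z^3+3(|\mathbf y|^2-1)z\big)$$
on a neighborhood of the unit disk, where $\mathbf y$ includes the coordinates of the base. The regularized differential is obtained by adding a compactly supported nonnegative function to the entry $3(z^2+|\mathbf y|^2-1)$ of the Jacobian matrix, so as to make this entry positive.

\begin{lemma}\label{lem:wrinkle}
There are an open set $O\subset V$ on which $\cF$ is defined by a submersion to $\bbR^q$, a map $u:V\to\bbR^k$, and maps $a:V\to\bbR^k$ and $h:V\to\bbR$ with compact support in $O$, such that
$$d_\cF u+c\,a\otimes d_\cF h$$
is invertible at every point of $V$, for every $c\ge1$.
\end{lemma}

\begin{proof}
Consider pairs $(u,A)$, where $u:V\to\bbR^k$ is a map and $A:T\cF\to\bbR^k$ is a trivialization. Call such a pair \emph{good near a closed set $C$} if there are finitely many disjoint closed balls $D_i$, each contained in a foliation chart, and maps $a_i,h_i$ supported in $\operatorname{int}D_i$, such that:

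a) $A=d_\cF u+\sum_ia_i\otimes d_\cF h_i$ near $C\cup\bigcup_i D_i$;

b) $d_\cF u+c\,a_i\otimes d_\cF h_i$ is invertible on $D_i$ for all $c\ge1$.

A fibered wrinkled map and its regularized differential satisfy these conditions, with $h_i$ a cut-off of the coordinate $z$.

Any pair is good near the empty set. Suppose that $(u,A)$ is good near $C$, and let $Q\subset\operatorname{int}Q'$ be two closed boxes in a foliation chart. We construct a pair which is good near $C\cup Q$. Put
$$C'=\Big(C\cup\bigcup D_i\Big)\setminus\bigcup\operatorname{int}D_i,$$
so that $A=d_\cF u$ near $C'$. Embed a neighborhood of $Q'$ in $\bbT^k\times\bbT^q$, respecting the foliations, and extend $u$ and $A$ to the torus. This is possible because $Q'$ is contractible. Apply Theorem \ref{thm:EM} relative to $C'\cap Q'$.

We get a pair $(u',A')$ whose wrinkles avoid $C'\cap Q'$, and are so small that those which meet $Q$ lie in $\operatorname{int}Q'$. Since $\partial D_i\subset C'$, each wrinkle meeting $Q$ either lies inside some $D_i$ or is disjoint from all the $D_i$. Let $Q''$ be the union of $Q$ and of the wrinkles of the second kind.

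Keep $(u,A)$ on $\bigcup D_i$ and outside $Q'$. Use $(u',A')$ near $Q''$, outside the $D_i$. In between, interpolate by means of a cut-off function and of the homotopy from $A$ to $A'$. The two pairs agree near $C'\cap Q'$, so the result is smooth, and it is good near $C\cup Q$.

After finitely many steps we have a pair which is good near $V$. Take $a=\sum a_i$ and $h=\sum h_i$, and let $O$ be the union of small disjoint neighborhoods of the $D_i$.
\end{proof}

\subsection{The stabilization theorem}

Recall that $\bbS^{m-1}$ has a regular $(k+1)$-system. Put $N=(k+1)m$.

\begin{thm}[Stabilization]\label{thm:stable}
Let $V$ be a closed manifold with a $k$-dimensional foliation whose tangent bundle is trivial. Then $V\times D^N$ has a regular $k$-system which, on a collar of the boundary, is a fixed regular system on the factor $\bbS^{N-1}$. In particular, if $V$ bounds a compact manifold $P$, then $\partial(P\times D^N)$ has rank at least $k$.
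\end{thm}

\begin{proof}
We work on $V\times W\times\bbR^m=V\times\bbR^N$, and denote the last coordinate by $w_0$. In this proof, $\beta_n$, $Z^n$, $s_n$, $\rho_i$ and $Y^i$ refer to the variable $w_0$.

\underline{Step 1}: \emph{Removing the wrinkles over $\Omega$.}

Take $O,u,a,h$ as in Lemma \ref{lem:wrinkle}. For a large constant $\Lambda$, put $x_0=\Lambda h$ and
\begin{equation}
\tilde u(p,w_0)=u(p)+\frac1\Lambda\,\big(x_0(p)-\psi(x_0(p),w_0)\big)\,a(p).
\end{equation}
Since $x-\psi$ is bounded, we have
$$d_\cF\tilde u=d_\cF u+(1-\partial_x\psi)\,a\otimes d_\cF h+O(1/\Lambda).$$
On $\Omega$, the factor $1-\partial_x\psi$ stays in the compact interval $[1,1+\max\kappa']$. We can therefore fix $\Lambda$ so large that $d_\cF\tilde u$ is invertible whenever $(x_0,w_0)\in\Omega$.

By Lemma \ref{lem:saw} iii), if $x_0$ is near $I_n$ and $w_0\in U_n\cap(K_n\cup K_{n+1})$, then $\tilde u$ is equal to
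$$u_n=u+(x_0-\psi_n)\,a/\Lambda .$$
Thus $u_n$ is a leafwise immersion near $x_0^{-1}(I_n)$. This set is compact, it is contained in $O$ because $0\notin I_n$, and it is empty for all but finitely many $n$. Apply Theorem \ref{thm:cut} to $x_0$, $I_n$ and $u_n$, with the same small $\varepsilon$ for all $n$. We obtain systems $X^{n,s}$ and functions $\varphi_n$.

\underline{Step 2}: \emph{A regular system $X$ on $V\times\bbR^N$.}

Where $x_0\in J_n$, and also where $x_0\in I_n$ and $w_0\notin\supp s_n$, put
\begin{equation}\label{eq:state}
X_t=(1-\beta_n)\,X_t^{\tilde u(\cdot,w_0)}+Z^n_t .
\end{equation}
This is smooth, because $\tilde u(\cdot,w_0)$ is a leafwise immersion near the support of $1-\beta_n$. On the open set $\{\beta_n<1\}$, the map $\tilde u$ is locally independent of $w_0$, by Lemma \ref{lem:saw} ii). So the $X_t$ commute there. They also commute in the interior of $\{\beta_n=1\}$, hence everywhere by continuity. The system is regular where $\beta_n>0$, because of its $w_0$-component. It is regular where $\beta_n=0$, because the model system is regular.

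Where $x_0\in I_n$ and $w_0\in U_n$, put $i=i(n)$. Let $\widehat X$ be the system $X^{n,s_n(w_0)}$, with $\partial_\theta$ replaced by $Y^i_*$. Since $s_n$ is a function of $\rho_i$ and $X^{n,s}$ does not depend on $\theta$, this is a regular system which preserves $\rho_i$ and commutes with $Y^i$. Put
\begin{equation}\label{eq:switch}
X_t=(1-\widehat\beta)\,\widehat X_t+\widehat\beta\,Y^i_t,\qquad \widehat\beta=(1-\varphi_n)\beta_n+\varphi_n\beta_{n+1}.
\end{equation}
On each level set of $\rho_i$, either $\beta_n=\beta_{n+1}$, or else $s_n=1$ and $\varphi_n$ is a first integral of $\widehat X$. So $\widehat\beta$ is a first integral of $\widehat X$ and of $Y^i$, and \eqref{eq:switch} is a system. Its $w_0$-component is $\widehat\beta Y^i_t$ plus a multiple of $Y^i_*$, so it is regular where $\widehat\beta>0$. Where $\widehat\beta=0$ it equals $\widehat X$, which is regular.

The two formulas agree for $w_0\in U_n\setminus\supp s_n$, since $X^{n,0}=X^{u_n}$. By P2 and by parts i) and ii) of Theorem \ref{thm:cut}, they also agree with \eqref{eq:state} for the index $n$ near the left end of $I_n$, and for the index $n+1$ near the right end. So they define a regular system $X$ on $V\times\bbR^N$.

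\underline{Step 3}: \emph{The behavior at infinity.}

For $0\le j\le k$, let $Y^{(j)}$ be the system $(Y_t)$ acting on $w_j$. On the set $\{|w_j|>R+2\}$ we have
$$X_t=g_jY_t^{(j)}+X'_t,$$
where $g_j\ge0$, neither $g_j$ nor $X'_t$ depends on $w_j$, and $X'_t$ has no $w_j$-component. Indeed, for $j=0$ we simply have $X=Y^{(0)}$ there. For $j\ge1$ we have $\alpha=0$ and $Z^{(j)}=Y^{(j)}$ there, and we use Theorem \ref{thm:cut} iv). In particular, on this set $X$ preserves $|w_j|$ and commutes with $Y^{(j)}$.

Put $o_j=\gamma(|w_j|-R-2)$, and replace $X$ by the system
$$\prod_{j=0}^k(1-o_j)\cdot X_t+\sum_{j=0}^ko_jY^{(j)}_t .$$
If some $o_j$ is positive, then the $w_j$-component of this vector field is a positive multiple of $Y_t^{(j)}$. If all the $o_j$ vanish, nothing has changed. So the new system is regular.

Outside a compact set, the new system equals $\sum_jo_jY^{(j)}$. This does not involve $V$, and is tangent to the round spheres of $\bbR^N$. Reparametrizing this family of systems on $\bbS^{N-1}$, we make it independent of the radius for large radii. This proves the first assertion.

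For the second one, write $\partial(P\times D^N)=(V\times D^N)\cup(P\times\bbS^{N-1})$, and use the same system of $\bbS^{N-1}$ on the second piece.
\end{proof}

\section{The rank of spheres}\label{sec:spheres}

\subsection{Foliations with trivial tangent bundle}

We use three classical results.

\begin{itemize}
\item Thurston \cite{Thurston}: a plane field of codimension $q\ge2$ is homotopic to the tangent bundle of a smooth foliation if its normal bundle is isomorphic to the normal bundle of a smooth Haefliger structure.
\item Haefliger \cite{Haefliger}: the homotopy fiber of the normal bundle map $B\Gamma_q\to BO(q)$ is $q$-connected. So every vector bundle of rank $q$ over a complex of dimension $q$ is the normal bundle of a smooth Haefliger structure.
\item James \cite{James}: the map $\bbR\bbP^{l-1}\to O(l)$, which sends a line to the reflection along it, induces a $2q$-connected map $\bbR\bbP^{l-1}/\bbR\bbP^{q-1}\to O(l)/O(q)$.
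\end{itemize}

\begin{prop}\label{prop:foliation}
If $d\ge2k+2$ and $\spn\bbS^d\ge k$, then $\bbS^d$ has a $k$-dimensional foliation with trivial tangent bundle.
\end{prop}

\begin{proof}
Let $\nu$ be the normal bundle of the plane field spanned by $k$ independent vector fields. It is stably trivial, of rank $q=d-k$, and $d\le2q-2$. So, for large $l$, it is induced from the vector bundle associated with $O(l)\to O(l)/O(q)$. By James's theorem, it is induced from the pull-back $\nu_0$ of that bundle to
$$\bbR\bbP^{l-1}\cup\operatorname{Cone}(\bbR\bbP^{q-1})\ \simeq\ \bbR\bbP^{l-1}/\bbR\bbP^{q-1}.$$
The bundle $\nu_0$ is trivial over $\bbR\bbP^{l-1}$, where the map to $O(l)/O(q)$ lifts to $O(l)$. Hence $\nu_0$ comes from the quotient by $\bbR\bbP^{l-1}$, which is the suspension of $\bbR\bbP^{q-1}$ and has dimension $q$.

By Haefliger's theorem, $\nu$ is the normal bundle of a Haefliger structure. By Thurston's theorem, our plane field is homotopic to the tangent bundle of a foliation, and this bundle is then trivial.
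\end{proof}

\subsection{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:density}}

By \eqref{eq:adams}, there is a power of two $a_k$ such that $\spn\bbS^n\ge k$ if and only if $a_k$ divides $n+1$. By Theorem \ref{thm:unbounded}, we can choose $m$ such that $\bbS^{m-1}$ has a regular $(k+1)$-system. Then $a_k$ divides $m$. Put
$$N=(k+1)m,\qquad n_0(k)=N+2k+2 .$$

Let $n\ge n_0(k)$ and $\spn\bbS^n\ge k$. Then $d=n-N$ is at least $2k+2$, and $a_k$ divides $d+1$. By Proposition \ref{prop:foliation}, the sphere $\bbS^d$ has a $k$-dimensional foliation with trivial tangent bundle. By Theorem \ref{thm:stable}, the sphere
$$\bbS^n=\partial(D^{d+1}\times D^N)$$
has a locally free $\bbR^k$-action. The converse implication is obvious, and Theorem \ref{thm:main} is proved.

All the spheres with $n+1=2^s\cdot(\text{odd})$ have the same span, which gives the first assertion of Corollary \ref{cor:density}. It follows that, for each $s$, all but finitely many of the exceptional $n$ satisfy $2^s\mid n+1$. So the exceptional set has density zero. \hfill$\square$

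\begin{remark}
The bound $n_0(k)$ is effective, but Proposition \ref{prop:step} makes it a tower of exponentials. This loss occurs only in Section \ref{sec:large}: any sphere $\bbS^{m-1}$ of rank at least $k+1$ gives $n_0(k)\le(k+1)(m+2)$. By Lima's theorem, exceptions do exist. We do not know whether there are only finitely many of them in all. The spheres $\bbS^{2^s-1}$ are the test cases.
\end{remark}

\end{document}
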